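\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, xcolor, a4wide, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\pair}[2]{\langle #1, #2^\vee \rangle}
\newcommand{\Perm}{\mathsf{Perm}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\definecolor{darkblue}{rgb}{0,0,0.7}
\newcommand{\defn}[1]{\emph{\color{darkblue}#1}}

\title{Kostant's tensor square conjecture for affine Lie algebras}
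\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible components of $V(\rho) \otimes V(\rho)$ for every affine Kac--Moody algebra.
Every dominant weight $\lambda \le 2\rho$ occurs, with exactly one exception, which is in type $A_2^{(2)}$.
This proves in all untwisted types the affine version, due to S.~Jeralds and S.~Kumar, of a conjecture of B.~Kostant, and it settles the same question in all twisted types.
The proof reduces the problem to finite type, where we construct components from filtrations of sums of roots similar to those of J.~Gay and V.~Pilaud.
\end{abstract}

\maketitle

\section{Introduction}

The exterior algebra of a simple Lie algebra is a direct sum of copies of $V(\rho) \otimes V(\rho)$, where $\rho$ is the sum of the fundamental weights~\cite{Kostant}.
Any component $V(\lambda)$ of this tensor square satisfies $\lambda \le 2\rho$ in dominance order, and B.~Kostant conjectured that every dominant weight $\lambda \le 2\rho$ occurs.
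This was proved in type $A$ in~\cite{BZ}, and up to a saturation factor in all types in~\cite{CKM}.
The exceptional types were checked by computer, and type $D$ follows from~\cite{CKM} and the saturation theorem announced in~\cite{OpenAI}.
Accounts of the problem can be found in~\cite{Boysal, BJ}.

S.~Jeralds and S.~Kumar~\cite{JK} extended the conjecture to affine Lie algebras, where the tensor square has infinitely many components.
They proved it in type $A_n^{(1)}$, and up to a saturation factor in the other untwisted types.
Further families of components were constructed for symmetrizable Kac--Moody algebras in~\cite{BP}.

In this paper we solve the affine problem.
Our main result (Theorem~\ref{thm:main}) states that for any affine Lie algebra, twisted or not, and any dominant weight $\lambda \le 2\rho$, the module $V(\lambda)$ is a component of $V(\rho) \otimes V(\rho)$, except for the single weight $\lambda = 2\rho - 3\alpha_0 - \alpha_1$ in type $A_2^{(2)}$.
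The proof needs the conjecture in all finite types, including types $B$ and $C$ which are listed as open in~\cite{BJ}, so we prove this first (Theorem~\ref{thm:finite}).
We use no saturation theorem and no computer calculation.

Our filtrations of short roots resemble the tool used by J.~Gay and V.~Pilaud to study the weak order on Weyl posets~\cite[Sect.~2.2]{GP}: a root written as a sum of roots can be assembled one summand at a time, from a prescribed first summand, so that all partial sums are roots.
We use our length preserving filtrations in two ways.
In Section~\ref{sec:roots}, they show that a singular dominant weight can be moved off a wall by adding a short root, while staying below the half sum of the short positive roots.
In Section~\ref{sec:finite}, each step of the filtration gives one parameter of a family of points in the affine Grassmannian, and this is exactly the dimension needed to keep a tensor product multiplicity positive.
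Section~\ref{sec:affine} passes to affine type by deleting a suitable node of the Dynkin diagram.

\section{Root systems}
\label{sec:roots}

We collect here the facts on finite root systems that we need, and refer to~\cite{Bourbaki} for background.

\subsection{Roots and weights}

Let $\Phi$ be a finite irreducible crystallographic root system with positive roots $\Phi^+$, simple roots $\Delta$ and Weyl group $W$.
If all roots have the same length, we call them all \defn{short}.
A short root $\beta$ satisfies $\pair{\beta}{\alpha} \ge -1$ for every root $\alpha \ne -\beta$.
Let $\rho$ and $\rho_s$ be the half sums of the positive roots and of the short positive roots.
For $\alpha \in \Delta$, the number $\pair{\rho_s}{\alpha}$ is $1$ if $\alpha$ is short and $0$ otherwise.
Moreover $\pair{\rho_s}{\beta} \ge 1$ for every short positive root $\beta$, since the short roots form a root system.

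We write $\mu \le \lambda$ when $\lambda - \mu \in \N\Delta$.
The \defn{height} $\hgt(\mu)$ is the sum of the coordinates of $\mu$ in the basis $\Delta$, and $\mu^+$ is the dominant element of $W\mu$.
Weights are always integral, while vectors may be real.
For a dominant weight $\mu$, the \defn{permutahedron} $\Perm(\mu)$ is the convex hull of $W\mu$.
A dominant vector $\xi$ lies in $\Perm(\mu)$ if and only if $\mu - \xi \in \R_{\ge 0}\Delta$.
The weights of the irreducible module $V(\mu)$ are the points of $\Perm(\mu) \cap (\mu + \Z\Phi)$.
We write $V(\lambda) \subseteq M$ when $V(\lambda)$ is a component of a module $M$.
By~\cite{PRV}, any two dominant weights $\lambda, \nu$ satisfy
\begin{equation}
\label{eq:PRV}
V(\lambda) \subseteq V\big((\lambda - \nu)^+\big) \otimes V(\nu).
\end{equation}

\subsection{Filtrations of short roots}

Let $J \subseteq \Delta$ be connected in the Dynkin diagram and contain a short root.
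We denote by $\Phi_J$ the root system spanned by $J$, and by $\theta_J$ its unique short root that is dominant with respect to $J$.
The following analogue of the filtrations of~\cite[Sect.~2.2]{GP} keeps all partial sums short.

\begin{lemma}
\label{lem:filtration}
Let $\alpha \in J$ be short, and let $m = \hgt(\theta_J)$.
\begin{enumerate}[(i)]
\item There are short roots $\alpha = \beta_1, \beta_2, \dots, \beta_m = \theta_J$ and simple roots $\gamma_1, \dots, \gamma_{m-1} \in J$ such that $\beta_{i+1} = \beta_i + \gamma_i = s_{\gamma_i}(\beta_i)$ for all $i < m$.
\item If $e \ge \alpha$ and $\pair{e}{\gamma} \ge 0$ for all $\gamma \in J$, then $e \ge \theta_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $\beta_i \ne \theta_J$, there is $\gamma_i \in J$ with $\pair{\beta_i}{\gamma_i} < 0$.
This number is $-1$ since $\beta_i$ is short and positive, which proves~(i).
For~(ii), suppose that $\beta_i \le e$ but $\beta_{i+1} \not\le e$.
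Then $e - \beta_i \in \N\Delta$ does not involve $\gamma_i$, so $\pair{e}{\gamma_i} \le \pair{\beta_i}{\gamma_i} = -1$, a contradiction.
\end{proof}

The steps in the next statement are of the kind that appear in the dominance order~\cite{Stembridge} and in central firing~\cite{GHMP}.

\begin{proposition}
\label{prop:step}
For any dominant weight $\kappa < \rho_s$, there is a connected set $J \subseteq \Delta$, orthogonal to $\kappa$ and containing a short root, such that $\kappa + \theta_J$ is dominant and $\kappa + \theta_J \le \rho_s$.
\end{proposition}

\begin{proof}
Since $e = \rho_s - \kappa$ has positive norm, there is a simple root $\alpha \le e$ with $\pair{e}{\alpha} > 0$.
This forces $\alpha$ to be short and orthogonal to $\kappa$.
Let $J$ be the connected component of $\alpha$ in the set of simple roots orthogonal to $\kappa$.
We have $\pair{e}{\gamma} = \pair{\rho_s}{\gamma} \ge 0$ for $\gamma \in J$, so $\theta_J \le e$ by Lemma~\ref{lem:filtration}\,(ii).
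Finally, if $\gamma \in \Delta$ satisfies $\pair{\theta_J}{\gamma} < 0$, then $\gamma$ is outside $J$ and adjacent to $J$.
Hence $\pair{\kappa}{\gamma} \ge 1$, while $\pair{\theta_J}{\gamma} = -1$.
\end{proof}

\subsection{Dominant points of permutahedra}

For $\sigma = \rho$, the next statement is essentially~\cite[Prop.~9]{CKM}, see also~\cite{Boysal}.
In that case we also allow $\Phi$ to be reducible.

\begin{lemma}
\label{lem:cube}
Let $\sigma \in \{\rho, \rho_s\}$.
If $\xi \in \Perm(2\sigma)$ is dominant, then $\xi - \sigma \in \Perm(\sigma)$.
\end{lemma}

\begin{proof}
We argue by induction on the support $I \subseteq \Delta$ of $d = 2\sigma - \xi \in \R_{\ge 0}\Delta$, the case $d = 0$ being clear.
Let $w_I$ be the longest element of the parabolic subgroup $W_I$.
Then $d_I = \sigma - w_I\sigma$ is the sum of the positive (resp.~short positive) roots of $\Phi_I$, so that $\pair{d_I}{\alpha} = 2\pair{\sigma}{\alpha} \ge \pair{d}{\alpha}$ for $\alpha \in I$.
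Thus $d_I - d \in \R I$ is dominant with respect to $I$, and therefore lies in $\R_{\ge 0} I$.
Let $t \in (0,1]$ be maximal such that $d - td_I \in \R_{\ge 0} I$.
If $t = 1$, then $\xi - \sigma = w_I\sigma$.
Otherwise $d' = (d - td_I)/(1-t)$ has smaller support than $d$, and $2\sigma - d'$ is dominant.
By induction, $\xi - \sigma = t\,w_I\sigma + (1-t)(\sigma - d')$ belongs to $\Perm(\sigma)$.
\end{proof}

\section{Tensor squares in finite type}
\label{sec:finite}

\subsection{Adding a short root}

We show that the steps of Proposition~\ref{prop:step} preserve tensor product components.
As in~\cite{Kiers, BJK}, we do so by exhibiting a large subvariety in a convolution fiber.

Let $G$ be the complex adjoint group with roots $\alpha^\vee$ for $\alpha \in \Phi$, so that the cocharacters of its maximal torus $T$ are the weights of $\Phi$.
Let $x_\alpha(c) = \exp(c\,e_\alpha)$ be the root subgroup of $\alpha^\vee$, and let $B$ be the Borel subgroup given by $\Phi^+$.
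Set $\cO = \C[[t]]$ and $K = G(\cO)$, and let $K_1$ be the kernel of the evaluation $K \to G$.
We have $t^\mu x_\alpha(f) t^{-\mu} = x_\alpha(t^{\pair{\mu}{\alpha}} f)$.
In the \defn{affine Grassmannian} $G(\C((t)))/K$, we denote by $[\mu]$ the class of $t^\mu$ and by $\Gr^\kappa$ the $K$-orbit of $[\kappa]$.

Fix two dominant weights $\lambda, \nu$.
For a dominant weight $\kappa$, set
\[
X(\kappa) = \Gr^\kappa \cap t^{-\nu}\Gr^\lambda.
\]
Its translate $t^\nu X(\kappa)$ is the open stratum of the fiber over $[\nu]$ of the convolution map for the pair $(\lambda, -w_\circ\kappa)$.
The geometric Satake correspondence thus gives the following criterion.

\begin{theorem}[{\cite{MV}, \cite[Props.~1.3, 2.2 and 3.1]{Haines}}]
\label{thm:satake}
We have $\dim X(\kappa) \le \hgt(\kappa + \lambda - \nu)$, with equality if and only if $V(\lambda) \subseteq V(\kappa) \otimes V(\nu)$.
Here, $\dim \varnothing = -\infty$.
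\end{theorem}

\begin{proposition}
\label{prop:add}
Assume that $\nu - \rho_s$ is dominant.
Let $J \subseteq \Delta$ be connected, orthogonal to $\kappa$ and contain a short root, and assume that $\kappa + \theta_J$ is dominant.
If $V(\lambda) \subseteq V(\kappa) \otimes V(\nu)$, then $V(\lambda) \subseteq V(\kappa + \theta_J) \otimes V(\nu)$.
\end{proposition}

\begin{proof}
Let $m = \hgt(\theta_J)$.
By Theorem~\ref{thm:satake}, it suffices to show that $\dim X(\kappa + \theta_J) \ge \dim X(\kappa) + m$.

\smallskip
\emph{A slice of $X(\kappa)$.}
The orbit $\Gr^\kappa$ fibers over a flag variety of $G$, and the fibers are the $K_1$-orbits.
By the Bruhat decomposition, $\Gr^\kappa$ is therefore the disjoint union of the sets $U_\eta K_1[\eta]$ for $\eta \in W\kappa$, where $U_\eta$ is the product of the groups $x_\alpha(\C)$ with $\alpha \in \Phi^+$ and $\pair{\eta}{\alpha} > 0$.
Moreover, the action map is injective on $U_\eta \times K_1[\eta]$.
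Since $B \subseteq K \cap t^{-\nu}Kt^\nu$, the variety $X(\kappa)$ is $B$-stable.
We can thus choose $\eta$ and an irreducible component $Y$ of $X(\kappa) \cap K_1[\eta]$ such that
\[
\dim U_\eta + \dim Y = \dim X(\kappa).
\]
As $J$ is orthogonal to $\kappa$, we can write $\eta = w\kappa$ with $w(J) \subseteq \Phi^+$.
Let $M$ be the subgroup of $G$ generated by $T$ and the groups $x_{w\alpha}(\C)$ for $\alpha \in \Phi_J$.
Since $t^\eta$ commutes with $M(\cO)$, the group $M(\cO)$ fixes $[\eta]$ and stabilizes $K_1[\eta]$.

\smallskip
\emph{A cone of dimension at least $m$.}
Take a filtration $\beta_1, \dots, \beta_m$ as in Lemma~\ref{lem:filtration}\,(i), and consider the orbits $O_i = \Ad(B \cap M)\,e_{w\beta_i}$.
They are stable under nonzero scalars.
The coroot $\beta_i^\vee$ is long, so its $\gamma_i^\vee$-string runs from $\beta_i^\vee$ to $\beta_{i+1}^\vee$.
Hence the leading coefficient of the polynomial $c \mapsto \Ad(x_{w\gamma_i}(c))\,e_{w\beta_i}$ is a nonzero multiple of $e_{w\beta_{i+1}}$, and $O_{i+1}$ lies in the closure of $O_i$.
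These two orbits are distinct, because every element of $O_i$ involves $e_{w\beta_i}$.
The closure $\Xi$ of $O_1$ is thus an irreducible cone with
\[
\dim \Xi \ge \dim O_m + m - 1 \ge m.
\]
We have $\pair{\nu}{(w\beta_1)} \ge 1$, since $w\beta_1$ is short and positive.
So $\Xi$ lies in the span of the $e_\alpha$ with $\pair{\nu}{\alpha} \ge 1$, which is $B$-stable.
It follows that
\begin{equation}
\label{eq:stabilize}
\exp(t^{-1}\xi) \in t^{-\nu}Kt^\nu \qquad \text{for all } \xi \in \Xi.
\end{equation}

\smallskip
\emph{Moving to the next orbit.}
We claim that
\begin{equation}
\label{eq:move}
\exp(t^{-1}\xi)\,K_1[\eta] \subseteq \Gr^{\kappa + \theta_J} \qquad \text{for all } \xi \in \Xi \smallsetminus \{0\}.
\end{equation}
Let $\beta = w\theta_J$.
As $\beta^\vee$ is the highest root of $M$, the set $\Ad(M)\,e_\beta \cup \{0\}$ is closed.
It contains $e_{w\beta_1}$ and therefore $\Xi$.
Hence $\exp(t^{-1}\xi)$ is $M$-conjugate to $x_\beta(t^{-1})$, which lies in $M(\cO)\,t^\beta M(\cO)$ by a computation in $\mathrm{SL}_2$.
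It is thus enough to show that $t^\beta K_1[\eta] \subseteq K[\eta + \beta]$.
Any element of $K_1$ can be written as $k\,x_{-\beta}(f)$, where $f \in t\cO$ and $k$ is a product of elements of $T(\cO)$ and of the groups $x_\alpha(t\cO)$ with $\alpha \ne -\beta$.
The factor $x_{-\beta}(f)$ fixes $[\eta]$.
Since $\beta$ is short, $\pair{\beta}{\alpha} \ge -1$ for $\alpha \ne -\beta$, so $t^\beta k t^{-\beta} \in K$.
This proves~\eqref{eq:move}, as $\eta + \beta = w(\kappa + \theta_J)$.

\smallskip
\emph{Counting dimensions.}
Consider the morphism $\Psi(u, \xi, y) = u\exp(t^{-1}\xi)\,y$ on the irreducible variety $U_\eta \times \Xi \times Y$.
By~\eqref{eq:stabilize} and~\eqref{eq:move}, it maps the dense open subset $\{\xi \ne 0\}$ into $X(\kappa + \theta_J)$.
It maps the subset $\{\xi = 0\}$ injectively into $\Gr^\kappa$.
So the fiber of $\Psi$ over a point of $Y$ is a single point.
By upper semicontinuity of the fiber dimension, $\Psi$ is generically finite onto its image.
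We obtain $\dim X(\kappa + \theta_J) \ge \dim U_\eta + \dim \Xi + \dim Y \ge \dim X(\kappa) + m$.
\end{proof}

\begin{corollary}
\label{coro:short}
Let $\lambda$ and $\nu - \rho_s$ be dominant weights.
If $\lambda - \nu$ is a weight of $V(\rho_s)$, then $V(\lambda) \subseteq V(\rho_s) \otimes V(\nu)$.
In particular, $V(\lambda) \subseteq V(\rho_s) \otimes V(\rho_s)$ for every dominant $\lambda \le 2\rho_s$.
\end{corollary}

\begin{proof}
The weight $\kappa = (\lambda - \nu)^+$ satisfies $\kappa \le \rho_s$, and $V(\lambda) \subseteq V(\kappa) \otimes V(\nu)$ by~\eqref{eq:PRV}.
Propositions~\ref{prop:step} and~\ref{prop:add} allow us to increase $\kappa$ until it reaches $\rho_s$.
The last sentence follows from Lemma~\ref{lem:cube}.
\end{proof}

\subsection{Two root lengths}

Let now $\Phi$ be of type $B_n$, $C_n$ or $F_4$.
Doubling the short roots gives a root system $\Phi'$ of the dual type with the same Weyl group.
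The half sum of its short positive roots is $\rho_\ell = \rho - \rho_s$.
We write $\le'$ for the dominance order of $\Phi'$.

\begin{proposition}
\label{prop:split}
For every dominant weight $\lambda \le 2\rho$, there is a dominant weight $\mu \le' 2\rho_\ell$ such that $x = \lambda - \mu - \rho_s$ is a weight of $V(\rho_s)$.
\end{proposition}

\begin{proof}
The condition $x \in \rho_s + \Z\Phi$ is automatic, so we only need $x \in \Perm(\rho_s)$.
We use the coordinates of~\cite{Bourbaki}.
In all three types, $W$ contains the signed permutations.
Hence if $y \in \Perm(\rho_s)$ and $|x_i| \le |y_i|$ for all $i$, then $x \in \Perm(\rho_s)$.

\smallskip
\emph{Type $B_n$.}
Here $\rho_s = (\frac12, \dots, \frac12)$ and $2\rho_\ell = (2n-2, \dots, 2, 0)$.
We need a partition $\mu$ of even size, whose partial sums are at most those of $2\rho_\ell$, and such that $\lambda - \mu \in \{0,1\}^n$.
Subtract $1$ from each of the $p$ nonzero parts of $\lambda$.
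The resulting partition $\pi$ satisfies the inequalities on partial sums, and we take $\mu = \pi$ if its size is even.
Otherwise, let $q$ be minimal with $\lambda_q = \lambda_p$.
For $j \ge p$, the $j$-th inequality is strict by parity.
It is also strict for $q \le j < p$, since equality would give $\pi_j \ge 2(n-j) > 2(n-j-1) \ge \pi_{j+1}$.
We can thus obtain $\mu$ by adding $1$ to $\pi_q$.

\smallskip
\emph{Type $C_n$.}
Here $\rho_s = (n-1, \dots, 1, 0)$ and $2\rho_\ell = (2, \dots, 2)$.
Let $k$ be the number of parts of $\lambda$ that are at least $2$, and take $\mu = (2^k, 0^{n-k})$.
By Lemma~\ref{lem:cube}, the vector
\[
y = (\lambda_1 - 2, \dots, \lambda_k - 2, 0, \dots, 0) - \rho_s
\]
lies in $\Perm(\rho_s)$.
We have $|x_i| \le |y_i|$ for all $i$, unless $i = n$ and $\lambda_n = x_n = 1$.
In the latter case, we still have $(x_1, \dots, x_{n-1}, 0) \in \Perm(\rho_s)$.
Let $S_j$ be the $j$-th partial sum of $\rho_s$.
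A sum of $j$ of the numbers $|x_i|$ is then at most $\max(S_j, S_{j-1} + 1)$, which is $S_j$ for $j < n$.
For $j = n$, it is at most $S_n + 1$ and has the parity of $S_n$.
Therefore $x \in \Perm(\rho_s)$.

\smallskip
\emph{Type $F_4$.}
Here $\rho_s = (\frac52; \frac12, \frac12, \frac12)$ and $2\rho_\ell = (6; 4, 2, 0)$.
The coordinates of $\lambda = (a; b_1, b_2, b_3)$ are all in $\Z$ or all in $\frac12 + \Z$.
They satisfy $b_1 \ge b_2 \ge b_3 \ge 0$ and
\[
b_1 + b_2 + b_3 \le a \le 11, \qquad a + b_1 \le 16, \qquad 2a + b_1 + b_2 \le 30, \qquad 3a + b_1 + b_2 + b_3 \le 42.
\]
If $a \le 3$, then $\lambda \le 2\rho_s$ and $\mu = 0$ works by Lemma~\ref{lem:cube}.
Otherwise, let $y_i = \lfloor b_i \rfloor$ and choose $m$ and $f$ as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|c}
\text{case} & m & f & z \\ \hline
a \in \{4, \dots, 9\}, \ y_1 \ge 3 & a-3 & (3,1,1) & (\frac12; \frac52, \frac12, \frac12) \\
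a \in \{4, \dots, 9\}, \ y_1 \le 2 & a-3 & (2,2,2) & (\frac12; \frac32, \frac32, \frac32) \\
a = 10 & 6 & (2,2,1) & (\frac32; \frac32, \frac32, \frac12) \\
a = 11 & 6 & (1,1,1) & (\frac52; \frac12, \frac12, \frac12) \\
a \in \{\frac72, \frac92, \dots, \frac{19}2\} & a - \frac72 & (2,1,1) & (1; 2, 1, 1) \\
a = \frac{21}2 & 6 & (1,1,1) & (2; 1, 1, 1)
\end{array}
\]
Set $p_i = \max(y_i - f_i, 0)$.
In each row, the inequalities on $\lambda$ give $p_1 + p_2 + p_3 \le m$, and also $p_1 \le 4$ and $p_2, p_3 \le 3$ when $m = 6$.
If $m + p_1 + p_2 + p_3$ is odd, add $1$ to $p_i$, where $i$ is the last index with $y_i > 0$ (or $i = 1$ if $y = 0$).
The sum $m + p_1 + p_2 + p_3$ is now even, $p_1 + p_2 + p_3 \le m \le 6$, and $m + p_i \le 10$ for all $i$.
Moreover $0 \le y_i - p_i \le f_i$ for all $i$, except when $y = 0$ and $m$ is odd, in which case $p = (1,0,0)$.
In all cases, the coordinates of $\lambda - (m; p) - \rho_s$ are bounded in absolute value by those of $z$.
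As $z \in W\rho_s$, this vector lies in $\Perm(\rho_s)$.
Since $b_1 \ge b_2 \ge b_3$, it remains in $\Perm(\rho_s)$ when we sort $p$ in decreasing order.
The resulting weight $\mu = (m; p)$ is dominant and satisfies $\mu \le' 2\rho_\ell$.
\end{proof}

\begin{theorem}
\label{thm:finite}
For any semisimple Lie algebra and any dominant weight $\lambda \le 2\rho$, we have $V(\lambda) \subseteq V(\rho) \otimes V(\rho)$.
\end{theorem}

\begin{proof}
We can assume that $\Phi$ is irreducible.
In types $A$, $D$ and $E$, this is Corollary~\ref{coro:short}.

In types $B$, $C$ and $F$, let $\chi$ and $\chi'$ denote the irreducible characters for $\Phi$ and $\Phi'$.
The half sum of the positive roots of $\Phi'$ is $\rho + \rho_s$, so Weyl's formula gives the classical identity $\chi_{\mu + \rho_s} = \chi_{\rho_s}\chi'_\mu$ for every dominant weight $\mu$ of $\Phi'$.
Writing $(\chi'_{\rho_\ell})^2 = \sum_\mu c_\mu \chi'_\mu$ with $c_\mu \ge 0$, we get
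\[
\chi_\rho^2 = \chi_{\rho_s}^2 (\chi'_{\rho_\ell})^2 = \sum\nolimits_\mu c_\mu \, \chi_{\rho_s} \, \chi_{\mu + \rho_s}.
\]
Take $\mu$ as in Proposition~\ref{prop:split}.
Corollary~\ref{coro:short} for $\Phi'$ gives $c_\mu > 0$, and Corollary~\ref{coro:short} for $\Phi$ shows that $\chi_\lambda$ occurs in $\chi_{\rho_s}\chi_{\mu + \rho_s}$.

In type $G_2$, write weights in the basis of fundamental weights, with $\dim V(1,0) = 7$.
The highest weights of $V(1,0)^{\otimes 2}$ are $(0,0)$, $(1,0)$, $(2,0)$, $(0,1)$, and those of $V(0,1)^{\otimes 2}$ are $(0,0)$, $(2,0)$, $(3,0)$, $(0,1)$, $(0,2)$.
The dominant weights below $2\rho$ are the fourteen $(a,b)$ with $2a + 3b \le 10$, and each of them is the sum of one weight from each list.
We conclude since the triples $(\lambda, \kappa, \nu)$ with $V(\lambda) \subseteq V(\kappa) \otimes V(\nu)$ are closed under addition.
\end{proof}

\section{Tensor squares in affine type}
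\label{sec:affine}

We follow the conventions of~\cite{Kac}.
Let $\fg$ be an affine Lie algebra of type $X_N^{(r)}$, with simple roots $\alpha_i$, Cartan matrix $a_{ij} = \pair{\alpha_j}{\alpha_i}$, fundamental weights $\Lambda_i$, null root $\delta = \sum_i a_i\alpha_i$ and $\rho = \sum_i \Lambda_i$.
A real root is \defn{long} if it has maximal length.

Let $d = \sum_i d_i\alpha_i$ with $d_i \in \N$.
We say that $d$ is \defn{admissible} if $2\rho - d$ is dominant, that is, if $\pair{d}{\alpha_i} \le 2$ for all $i$.
It is \defn{realized} if $V(2\rho - d) \subseteq V(\rho) \otimes V(\rho)$, and \defn{$k$-realized} if $V(2\Lambda_k - d) \subseteq V(\Lambda_k) \otimes V(\Lambda_k)$.

\subsection{Linear forms}

Let $\cU$ be the algebra generated by the Chevalley generators $f_i$, graded by $\deg f_i = \alpha_i$.
It is presented by the Serre relations, and $V(\kappa) = \cU / \sum_i \cU f_i^{\kappa_i + 1}$ where $\kappa_i = \pair{\kappa}{\alpha_i}$.
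Taking coinvariants under the $f_i$ in the completely reducible module $V(\kappa) \otimes V(\kappa)$, we see that the multiplicity of $V(2\kappa - d)$ is the dimension of the part of degree $d$ of
\begin{equation}
\label{eq:quotient}
\cU \Big/ \sum\nolimits_i \big( f_i^{\kappa_i + 1}\cU + \cU f_i^{\kappa_i + 1} \big).
\end{equation}
This holds in finite type as well.
We give three ways to show that this part is not zero.

\begin{lemma}
\label{lem:monotone}
Let $(a'_{ij})$ be a Cartan matrix of finite type on the same index set, with $|a'_{ij}| \le |a_{ij}|$.
If $\sum_j a'_{ij}d_j \le 2$ for all $i$, then $d$ is realized.
\end{lemma}

\begin{proof}
The Serre relations for $(a'_{ij})$ imply those for $(a_{ij})$.
So the quotient~\eqref{eq:quotient} for $\kappa = \rho$ surjects onto its analogue for $(a'_{ij})$, which is not zero in degree $d$ by Theorem~\ref{thm:finite}.
\end{proof}

Two words in the indices $i$ are \defn{equivalent} if they differ by swaps of adjacent letters $i, j$ with $a_{ij} = 0$.
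A word is \defn{rigid} if no equivalent word has a factor $i^p j i^q$ with $a_{ij} < 0$ and $p + q = 1 - a_{ij}$.
Words of this kind index the homogeneous representations of~\cite{KR}.

\begin{lemma}
\label{lem:words}
Consider a rigid word of degree $d$ such that no equivalent word starts or ends with $i^{\kappa_i + 1}$ for any $i$.
Then $V(2\kappa - d) \subseteq V(\kappa) \otimes V(\kappa)$.
\end{lemma}

\begin{proof}
The linear form on the free algebra that takes the value $1$ on the equivalent words and $0$ on all other words vanishes on the ideal of Serre relations.
It descends to~\eqref{eq:quotient}.
\end{proof}

The third construction gives special cases of the root components studied in~\cite{Kumar, JKroot}.

\begin{lemma}
\label{lem:adjoint}
The vector $r\delta$ is realized.
If $\alpha_k$ is long and $2 \le m < ra_k$, then there is a $k$-realized root $\gamma$ with $\gamma_k = m$.
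\end{lemma}

\begin{proof}
For a positive root $\gamma$, a nonzero $y \in \fg_\gamma$ and a Cartan element $h$ with $\gamma(h) \ne 0$, consider the linear form $u \mapsto (y \,|\, \ad(u)h)$ on $\cU$.
It is not zero on $\fg_{-\gamma}$.
It descends to~\eqref{eq:quotient} as soon as $(\ad f_i)^{\kappa_i + 1}$ kills $h$ and $y$ for all $i$.
Note that $(\ad f_i)^2 h = 0$ always holds.

Take first $\gamma = r\delta$ and $\kappa = \rho$.
We need that $r\delta - 2\alpha_i$ is not a root.
Its length is twice that of $\alpha_i$, which is only possible in type $A_{2n}^{(2)}$ with $i = 0$, where it is twice the real root $\delta - \alpha_0$.

Take now $\kappa = \Lambda_k$, and choose $h$ with $\alpha_k(h) = 1$ and $\alpha_i(h) = 0$ for $i \ne k$.
Let $\gamma$ be a root of minimal height with $\gamma_k = m$.
Then $[f_i, y] = 0$ for $i \ne k$.
Since $\alpha_k$ is long, every root $\beta$ satisfies $|\pair{\beta}{\alpha_k}| \le 2$, with equality only for $\beta \in \pm\alpha_k + \Z\delta$.
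So if $\gamma - 2\alpha_k$ were a root, we would have $\gamma = \alpha_k + q\delta$, and $r$ would divide $q$ by~\cite[Prop.~6.3]{Kac}.
This would give $m \equiv 1 \pmod{ra_k}$, a contradiction.
\end{proof}

\subsection{Deleting a node}

Fix an index $k$.
Let $\fl \oplus \fu$ be the parabolic subalgebra generated by the Cartan subalgebra, all $f_i$, and the $e_i$ with $i \ne k$, where $\fl$ is its Levi factor.
The algebra $[\fl, \fl]$ is semisimple of finite dimension.
We denote by $\bar\xi$ the restriction of a weight $\xi$ to it, and permutahedra now refer to its Weyl group.
Note that $\bar\delta = 0$ and that $\bar\rho$ is its Weyl vector.

\begin{proposition}
\label{prop:levi}
Let $d$ be admissible, let $\lambda = 2\rho - d$, and let $k$ minimize $d_k/a_k$.
Then $\bar\lambda \in \Perm(2\bar\rho)$.
If $\gamma$ is $k$-realized with $\gamma_k = d_k$, then each of the following conditions implies that $d$ is realized:
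\begin{enumerate}[(i)]
\item $\bar\lambda + \bar\gamma \in \Perm(2\bar\rho)$,
\item $-\bar\gamma \in \Perm(2\bar\rho)$,
\item $\pair{\gamma}{\alpha_i} \ge -2$ for all $i \ne k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The vector $2\bar\rho - \bar\lambda$ is the restriction of $d - (d_k/a_k)\delta$, which is a nonnegative combination of the $\alpha_i$ with $i \ne k$.
Hence $\bar\lambda \in \Perm(2\bar\rho)$.
The weight $-\bar\gamma$ is dominant, since $2\Lambda_k - \gamma$ is.
Condition~(iii) says that $2\bar\rho + \bar\gamma$ is dominant, so it implies~(ii).
Under~(ii), Lemma~\ref{lem:cube} shows that $\bar\lambda - \bar\rho$ and $-\bar\gamma - \bar\rho$ belong to $\Perm(\bar\rho) = -\Perm(\bar\rho)$, and their difference gives~(i).

Assume~(i).
The weight $\pi = (\bar\lambda + \bar\gamma)^+$ lies in the root lattice of $[\fl, \fl]$ because $\gamma_k = d_k$.
So $\pi \le 2\bar\rho$, and we deduce from~\eqref{eq:PRV} and Theorem~\ref{thm:finite} that
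\begin{equation}
\label{eq:triple}
V(\bar\lambda) \subseteq V(-\bar\gamma) \otimes V(\pi) \subseteq V(-\bar\gamma) \otimes V(\bar\rho) \otimes V(\bar\rho).
\end{equation}

For a dominant weight $\xi$, the quotient $E(\xi) = V(\xi)/\fu V(\xi)$ is the irreducible $\fl$-module of highest weight $\xi$.
Let $E = E(\rho - \Lambda_k)$, and consider the map of $(\fl \oplus \fu)$-modules
\[
V(\rho) \longrightarrow V(\Lambda_k) \otimes V(\rho - \Lambda_k) \longrightarrow V(\Lambda_k) \otimes E.
\]
The highest weight line $\C v$ of $V(\Lambda_k)$ is $\fl$-stable, so the image contains $v \otimes E$.
Since $\fu$ acts by zero on $E$ and $v$ generates $V(\Lambda_k)$ under $\fu$, the map is onto.
We take its tensor square, project $V(\Lambda_k)^{\otimes 2}$ onto $V(2\Lambda_k - \gamma)$, and pass to $\fu$-coinvariants.
This gives a surjection of $\fl$-modules
\[
V(\rho)^{\otimes 2} \big/ \fu\,V(\rho)^{\otimes 2} \longrightarrow E(2\Lambda_k - \gamma) \otimes E \otimes E.
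\]
The weights of the target are congruent to $\lambda$ modulo the $\alpha_i$ with $i \ne k$, so they are determined by their restrictions.
By~\eqref{eq:triple}, the target thus contains $E(\lambda)$.
The source is the sum of the $E(\xi)$ over the components $V(\xi)$ of $V(\rho)^{\otimes 2}$, and $V(\lambda)$ must be one of them.
\end{proof}

\subsection{Adding the null root}

As in~\cite{JK}, we use the coset construction of Goddard, Kent and Olive~\cite{GKO}; see~\cite[Chap.~12]{Kac}, and~\cite{KW} for the twisted types.
Adding the Sugawara operators of the two factors of $V(\rho) \otimes V(\rho)$ and subtracting those of the diagonal action gives operators $L_{-1}, L_0, L_1$ with the following properties.
They commute with $[\fg, \fg]$, and $L_j$ shifts weights by $jr\delta$.
The operators $L_1$ and $L_{-1}$ are adjoint for the positive definite contravariant form, and $[L_1, L_{-1}] = 2L_0$.
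Finally, $L_0$ acts on each component $V(\lambda)$ by $a - b\,(\lambda \,|\, \lambda + 2\rho)$, where $a \in \R$ and $b > 0$ do not depend on $\lambda$.

\begin{lemma}
\label{lem:virasoro}
If $d$ is realized, then so is $d + r\delta$.
\end{lemma}

\begin{proof}
For $d = 0$, this is Lemma~\ref{lem:adjoint}.
Otherwise, let $v$ be a highest weight vector of weight $\lambda = 2\rho - d$.
The eigenvalue of $L_0$ in weight $2\rho$ is nonnegative, since $2L_0 = L_1L_{-1}$ there.
Its eigenvalue on $v$ is larger by $b\,(d \,|\, \lambda + 4\rho) > 0$.
Hence $\|L_{-1}v\|^2 = \|L_1v\|^2 + 2\langle L_0v, v \rangle > 0$, and $L_{-1}v$ is a highest weight vector of weight $\lambda - r\delta$.
\end{proof}

\subsection{The components}

We can now prove our main result.
In type $A_2^{(2)}$, we have $a_{01} = -4$, $a_{10} = -1$ and $\delta = 2\alpha_0 + \alpha_1$.

\begin{theorem}
\label{thm:main}
Let $\fg$ be an affine Lie algebra and $\lambda$ a dominant weight.
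Then $V(\lambda)$ is a component of $V(\rho) \otimes V(\rho)$ if and only if $\lambda \le 2\rho$, except that $V(2\rho - 3\alpha_0 - \alpha_1)$ is not a component when $\fg$ is of type $A_2^{(2)}$.
\end{theorem}

\begin{proof}[Proof in all types other than $A_2^{(2)}$]
The condition $\lambda \le 2\rho$ is clearly necessary.
Conversely, let $d$ be admissible.
By Lemma~\ref{lem:virasoro}, we can assume that $d \not\ge r\delta$.
Among the indices minimizing $d_k/a_k$, choose $k$ with $\alpha_k$ as long as possible, and set $m = d_k$.
Then $m < ra_k$ and $d_i \ge ma_i/a_k$ for all $i$, with strict inequality when $\alpha_i$ is longer than $\alpha_k$.

\smallskip
\emph{Case 1: $m \le 1$ or $\alpha_k$ is long.}
If $m \le 1$, then $\gamma = m\alpha_k$ is $k$-realized by~\eqref{eq:quotient}.
Otherwise, let $\gamma$ be given by Lemma~\ref{lem:adjoint}.
Condition~(iii) of Proposition~\ref{prop:levi} holds whenever the squared lengths of real roots differ by a factor at most $2$.
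This leaves three types.
\begin{itemize}
\item In type $A_{2n}^{(2)}$ with $n \ge 2$, the long simple root has $ra_k = 2$. So $m \le 1$, and~(iii) holds.
\item In type $G_2^{(1)}$, we also have $m \le 1$, and~(iii) only fails when $k$ is the middle node and $m = 1$. Then $[\fl, \fl]$ has type $A_1 \times A_1$ and $-\bar\gamma = (1,3)$ in the basis of fundamental weights. The coordinates of $\bar\lambda$ are odd and at most $2$, so $\bar\lambda + \bar\gamma = (0,-2)$ and~(i) holds.
\item In type $D_4^{(3)}$, condition~(iii) can only fail when $\alpha_k$ is long. Then $[\fl, \fl]$ has type $A_2$, and $-\bar\gamma$ is one of $(0,0)$, $(1,1)$, $(3,0)$, $(0,3)$, the dominant restrictions of roots. So~(ii) holds.
\end{itemize}

In the remaining cases, $\alpha_k$ is not long and $ra_k \ge 3$.
The possibilities are listed in Table~\ref{table:types}.
There, the diagram is a path labeled from $0$, except in type $A_{2n-1}^{(2)}$ where $0$ and $1$ are both attached to $2$.

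\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l|l|l}
type & $(a_0, a_1, \dots)$ & entries $\le -2$ & $k$ in Case 2 & $k$ in Case 3 \\ \hline
$F_4^{(1)}$ & $(1,2,3,4,2)$ & $a_{32} = -2$ & $3$ & \\
$G_2^{(1)}$ & $(1,2,3)$ & $a_{21} = -3$ & $2$ & \\
$A_{2n}^{(2)}$, $n \ge 2$ & $(2,\dots,2,1)$ & $a_{01} = a_{n-1,n} = -2$ & $0$ & $1, \dots, n-1$ \\
$A_{2n-1}^{(2)}$, $n \ge 3$ & $(1,1,2,\dots,2,1)$ & $a_{n-1,n} = -2$ & & $2, \dots, n-1$ \\
$E_6^{(2)}$ & $(1,2,3,2,1)$ & $a_{23} = -2$ & $2$ & $1$ \\
$D_4^{(3)}$ & $(1,2,1)$ & $a_{12} = -3$ & $1$ & $0$
\end{tabular}
\caption{The simple roots $\alpha_k$ that are not long and satisfy $ra_k \ge 3$.}
\label{table:types}
\end{table}

\emph{Case 2.}
We add $1$ to the entry $a_{kj} \le -2$ in row $k$ of the Cartan matrix.
The new matrix has finite type, and only the $k$-th inequality of Lemma~\ref{lem:monotone} needs to be checked.
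\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|l}
\text{type} & \text{new type} & m \text{ at most} & \sum_j a'_{kj}d_j \\ \hline
F_4^{(1)} & A_5 & 3 & 2m - d_2 - d_4 \le 3m/4 \\
G_2^{(1)} & B_3 & 2 & 2m - 2d_1 \le 2m/3 \\
A_{2n}^{(2)} & C_{n+1} & 3 & 2m - d_1 < m \\
E_6^{(2)} & A_5 & 5 & 2m - d_1 - d_3 \le 2m - 2\lceil 2m/3 \rceil \\
D_4^{(3)} & C_3 & 5 & 2m - d_0 - 2d_2 \le m/2
\end{array}
\]
In each row, this integer is at most $2$, so $d$ is realized.

\smallskip
\emph{Case 3.}
We have $m \in \{2,3\}$, and $m = 2$ in type $D_4^{(3)}$.
Let $\gamma$ be the degree of the following word.
\begin{itemize}
\item In types $A_{2n}^{(2)}$ and $A_{2n-1}^{(2)}$, take $kuk$ if $m = 2$ and $kukvk$ if $m = 3$. Here $v = (k+1, \dots, n-1, n, n-1, \dots, k+1)$, while $u = (k-1, \dots, 1, 0, 0, 1, \dots, k-1)$ in the first type and $u = (k-1, \dots, 2, 1, 0, 2, \dots, k-1)$ in the second.
\item In type $E_6^{(2)}$, take $12321$ if $m = 2$ and $1232413201$ if $m = 3$.
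\item In type $D_4^{(3)}$, take $01210$.
\end{itemize}
Between two consecutive occurrences of a letter $i$, there are either at least two letters $j$ with $a_{ij} < 0$, or one letter $j$ with $a_{ij} \le -2$.
The only exception is the factor $00$ in type $A_{2n}^{(2)}$, where a forbidden factor $0^p10^q$ would need three zeros.
So all these words are rigid.
Every equivalent word starts and ends with a single $k$, so $\gamma$ is $k$-realized by Lemma~\ref{lem:words}.
For $m = 3$, we have $\gamma = \delta + \alpha_k$.
For $m = 2$, the nonzero values of $\pair{\gamma}{\alpha_i}$ with $i \ne k$ are $-2$ in the first two types, $-2$ and $-1$ in type $E_6^{(2)}$, and $-1$ in type $D_4^{(3)}$.
Condition~(iii) of Proposition~\ref{prop:levi} thus holds in all cases.
\end{proof}

\begin{proof}[Proof in type $A_2^{(2)}$]
The admissible vectors are the pairs $d = (p,q) \in \N^2$ with $2q - 2 \le p \le 2q + 1$.
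The vectors $(0,0)$ and $(1,0)$ are realized.
For $q \ge 1$ and $\varepsilon, \varepsilon' \in \{0,1\}$, the word $0^\varepsilon 1(001)^{q-1}0^{\varepsilon'}$ is rigid, so Lemma~\ref{lem:words} covers all $p \le 2q$.
Every word of degree $(3,1)$ starts or ends with $00$, so $(3,1)$ is not realized by~\eqref{eq:quotient}.

By Lemma~\ref{lem:virasoro}, it remains to realize $(7,3)$.
Let $N(d)$ be the coefficient of $e^d$ in $\prod_{\alpha > 0}(1 + e^\alpha)$, all root multiplicities being $1$ in this type.
By the Weyl--Kac formula, $N(d)$ is the multiplicity of the weight $\rho - d$ in $V(\rho)$, and $V(2\rho - d)$ occurs in the tensor square with multiplicity $\sum_w (-1)^{\ell(w)} N\big(d - 2(\rho - w\rho)\big)$.
The positive roots $(p,q)$ with $q \le 3$ are $(1,0)$, the $(p,1)$ with $0 \le p \le 4$, the $(p,2)$ with $3 \le p \le 5$, and the $(p,3)$ with $4 \le p \le 8$.
For $d = (7,3)$, the sum is therefore $N(7,3) - N(5,3) - N(7,1) = 12 - 10 - 0 = 2$.
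\end{proof}

\begin{remark}
The same obstruction appears in every symmetrizable Kac--Moody algebra with an entry $a_{ij} \le -4$: the vector $3\alpha_i + \alpha_j$ is admissible but not realized.
So Kostant's conjecture cannot extend to all such algebras.
We do not know for which indefinite types it holds.
\end{remark}

\end{document}
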